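# Exact persistence asymptotics for integrated random walks and Lévy processes with finite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aurzada and Dereich proved that the persistence probabilities of integrated random walks and Lévy processes with exponential moments agree with the Brownian ones up to powers of $\log T$. We prove that the ratio converges to a positive constant, for all their kernels and assuming only finite variance. For fractional integration of any order $\alpha>0$ we obtain the exact asymptotics $CT^{-\theta(\alpha)}$.

## 1. Introduction

Let $\mathcal X_2$ be the class of Lévy processes and random walks $X$ with $X_0=0$, $\mathbb EX_1=0$ and $0<\mathbb EX_1^2<\infty$. For a random walk we set $X_t=X_{\lfloor t\rfloor}$. Throughout, $W$ is a standard Brownian motion.

A *kernel* is a locally integrable function $K\ge0$ on $[0,\infty)$, not a.e. zero, such that for some $\kappa\ge1$ and $t_0>0$,
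$$K(t)\le\kappa K(s)\qquad\text{whenever }t_0\le s\le t\le 2s.\tag{K}$$
Condition (K) holds if $K$ is ultimately decreasing or weakly equivalent to a regularly varying function. It therefore covers the kernels of [AD]. For $J\in\{\mathbb N_0,\mathbb R_+\}$ put
$$\bar K(t)=\int_0^tK,\qquad A_t(x)=\int_0^tK(t-s)x_s\,ds,\qquad P_{X,K,J,b}(T)=\mathbb P\Big(\sup_{t\in J\cap[0,T]}A_t(X)\le b\Big).$$

### Previous results

Aurzada and Dereich [AD] assumed that $X_1$ has an exponential moment. They showed that $P_{X,K,J,1}(T)/P_{W,K,J,1}(T)$ lies between two powers of $\log T$. For $K(s)=s^{\alpha-1}/\Gamma(\alpha)$ they deduced the decay $T^{-\theta(\alpha)+o(1)}$, where $\theta(\alpha)\in(0,1/2]$ and $\theta(1)=1/4$. They conjectured that, for suitable kernels, $J=\mathbb N_0$ and $J=\mathbb R_+$ give the same order. To my knowledge, theirs is still the best universality result for general kernels and for $\alpha\ne1$. See [AS, AK] for background.

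More is known for the once integrated random walk, $K\equiv1$.

- Sinai [S] found the order $n^{-1/4}$ for the simple random walk. Dembo, Ding and Gao [DDG] proved this order, up to constants, under finite variance.
- Vysotsky [V] proved the asymptotics $Cn^{-1/4}$ for right-continuous and right-exponential walks.
- Denisov and Wachtel [DW] proved $Cn^{-1/4}$ under a moment of order $2+\delta$. They stated the expectation that finite variance suffices.

Sharp asymptotics have also been obtained for additive functionals of Markov processes that cannot jump over zero [BBT], and for rough fractional Brownian motion [M]. These results do not cover the present setting.

### New results

In both theorems, $X\in\mathcal X_2$, $J\in\{\mathbb N_0,\mathbb R_+\}$ and $b>0$. For random walks, $b=0$ is also allowed.

**Theorem 1.** For every kernel $K$, the limit
$$\lim_{T\to\infty}\frac{P_{X,K,J,b}(T)}{P_{W,K,\mathbb R_+,1}(T)}$$
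exists and lies in $(0,\infty)$. The same holds if $K$ is replaced in the numerator by a kernel $\tilde K$ with $\int_0^t|\tilde K-K|=O(t^{-\delta}\bar K(t))$ for some $\delta>0$.

**Theorem 2.** Let $\alpha>0$, and let $K$ be a kernel with $\int_0^t|K(s)-cs^{\alpha-1}|\,ds=O(t^{\alpha-\delta})$ for some $c,\delta>0$. Then there is $C\in(0,\infty)$ such that
$$P_{X,K,J,b}(T)\sim CT^{-\theta(\alpha)}.$$

**Corollary 3.** Let $S^{(1)}\in\mathcal X_2$ be a random walk and let $S^{(r+1)}_n=\sum_{i\le n}S_i^{(r)}$. For all $r\ge1$ and $b\ge0$ there are $C,C'\in(0,\infty)$ such that
$$\mathbb P\Big(\max_{1\le k\le n}S_k^{(r+1)}\le b\Big)\sim Cn^{-\theta(r)},\qquad \mathbb P\Big(\max_{1\le k\le n}S_k^{(r+1)}<0\Big)\sim C'n^{-\theta(r)}.$$

Theorem 1 removes both the logarithmic factors and the exponential moments from [AD], and proves their conjecture on time sets. For $\alpha\ne1$, Theorem 2 appears to be new even for Brownian motion. The case $r=1$ of Corollary 3 confirms the expectation in [DW]. The second moment cannot be replaced by any moment of lower order, because the exponent can then change [DDG, Remark 1.2]. We do not compute $\theta(\alpha)$ or the constants.

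### Method

Section 3 proves a ratio limit theorem for Brownian noise by constructing exact regeneration times, although $A$ may have infinite memory. Sections 4 and 5 replace $X$ by Brownian motion one dyadic block at a time, with summable relative errors.

Several ingredients are borrowed. Correlation inequalities and Cameron–Martin shifts are used as in [AD]. Anti-concentration through Sperner's theorem goes back to Erdős, Kolmogorov and Rogozin; see [AGKW] for monotone functions. The regeneration combines Athreya–Ney–Nummelin splitting with a decomposition in the spirit of Kesten's irreducible bridges. Section 4 uses Lindeberg's replacement idea and Campanato's iteration of polynomial approximations.

## 2. A priori estimates

Replacing $X$ by $-X$, we study the constraints $A_t\ge-b$ from now on. Fix $K$ and $J$, and enlarge $t_0$ so that $\bar K(t_0)>0$. "Dyadic" means of the form $2^k$ with $k\in\mathbb N_0$. Write
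$$\|x\|_t=\sup_{s\le t}|x_s|,\qquad W^u_t=(W_t-W_u)1_{t\ge u},\qquad x\oplus_u\sigma W=x_{\cdot\wedge u}+\sigma W^u.$$
In the last expression, $W^u$ is independent of $x|_{[0,u]}$, and always $\sigma\in[1/2,1]$.

For $u\ge2t_0$ define the *margin*
$$m_{u,T}(x)=\inf_{t\in J\cap(u,T]}A_t(x)/\bar K(t),\qquad\inf\emptyset=\infty.$$
It is increasing in $x$ and positively homogeneous, and $m_{u,T}(x+c)=m_{u,T}(x)+c$. Hence it is 1-Lipschitz in the supremum norm.

By (K), for $t\ge u\ge2t_0$ and every interval $I\subset[0,u/4]$,
$$\int_IK(t-s)\,ds\le\frac{4\kappa|I|}{u}\int_{u/4}^{u/2}K(t-s)\,ds.\tag{1}$$

Call a time $u$ *clean* for $x$ if $\int_r^uK(t-s)x_s\,ds\ge0$ for all $0\le r\le u\le t$. From (1) and the definition we get:

- **(C1)** If $u\ge 2t_0$, $a\ge0$, $x\ge-a$ on $[0,u/4]$ and $x\ge\kappa a$ on $[u/4,u]$, then $u$ is clean.
- **(C2)** If $u$ is clean and $x\ge0$ on $[u,u']$, then every $t\in[u,u']$ is clean. In particular $A_t(x)\ge0$ there.

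### 2.1 Brownian estimates

For $a>0$ let $G_T(a)=\mathbb P(A_t(a+W)\ge0\text{ for all }t\in J\cap[0,T])$.

**Lemma 4.** There are $C$ and $M\ge\kappa$, depending only on $K$, such that the following hold for all $T>0$ and $u\ge2t_0$.

(a) $G_T(\lambda\sqrt u)\le C\lambda G_T(\sqrt u)$ for $\lambda\ge1$.

(b) For every deterministic path $f$ and every $z\ge0$,
$$\mathbb P\big(m_{u,T}(f\oplus_u\sigma W)\ge-z\big)\le CG_T(\sqrt u)\Big(1+\frac{\|f\|_u+z}{\sqrt u}\Big).$$

(c) Let $\Gamma_u$ be the set of paths with $f\ge-\sqrt u$ on $[0,u/4]$ and $f\ge M\sqrt u$ on $[u/4,u]$. For $f\in\Gamma_u$,
$$\mathbb P\big(m_{u,T}(f\oplus_u\sigma W)\ge0\big)\ge G_T(\sqrt u)/2.$$

*Proof.* Write $G=G_T$ and $H_u(a)=\mathbb P(m_{u,T}(a+W^u)\ge0)$ for $a\ge0$. The event $\{\min_{[0,u]}W\ge-\sqrt u\}$ has probability above $1/2$ and is independent of $W^u$. On it, $a+\sqrt u+W\ge a+W^u$. Thus
$$H_u(a)\le2G(a+\sqrt u).\tag{2}$$

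Suppose that for some $v\ge2t_0$ and some $D$ we have $G(\lambda\sqrt v)\le D\lambda G(\sqrt v)$ for all $\lambda\ge1$. We claim that (c) then holds at $v$, with $M=M(D,\kappa)$.

Put $R=\max_{[0,v]}W/\sqrt v$. Since $\sqrt v+W\le(1+R)\sqrt v+W^v$, (2) gives
$$G(\sqrt v)\le H_v(L\sqrt v)+2DG(\sqrt v)\,\mathbb E[2+R;\,R>L-1].$$
So $H_v(L\sqrt v)\ge G(\sqrt v)/2$ for a large $L=L(D)$. Take $M=(1+\kappa)(L+1)$. For $f\in\Gamma_v$, apply (C1) and (C2) to $f_{\cdot\wedge v}-L\sqrt v$. For $t\ge v$ this gives
$$A_t(f\oplus_v\sigma W)\ge A_t(L\sqrt v+\sigma W^v)\ge\sigma A_t(L\sqrt v+W^v),$$
which proves the claim.

Now let $\Lambda=\sup_{a\ge\sqrt u}G(a)/a<\infty$, and choose $v\ge u$ with $G(\sqrt v)/\sqrt v\ge\Lambda/2$. The claim applies to $v$ with $D=2$. By the reflection principle, with probability at least $c\sqrt{u/v}$ the path $\sqrt u+W$ is nonnegative on $[0,v]$ and belongs to $\Gamma_v$. Hence
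$$G(\sqrt u)\ge c\sqrt{u/v}\,G(\sqrt v)/2\ge c\sqrt u\,\Lambda/4.$$
This is (a). The claim now gives (c) for every $u$. The probability in (b) is at most $H_u(2\|f\|_u+2z)$, so (b) follows from (2) and (a). ∎

### 2.2 Models

A *model* consists of a càdlàg process $x$, a dyadic time $v_0$, a number $b\ge0$ and a set of paths $B$, with the following properties.

- The process $x$ has independent increments, $x_0=0$ and $\mathbb E\|x\|_{v_0}^2<\infty$.
- After $v_0$, its increments are those of a member of $\mathcal X_2$ with variance in $[1/4,1]$ per unit time.
- The set $B$ is a countable intersection of sets $\{\int_0^{v_0}g(s)x_s\,ds\ge c\}$ or $\{\int_0^{v_0}g(s)x_s\,ds>c\}$, with $g\ge0$ integrable.

For $T\ge v_0$ put
$$E_T=B\cap\{A_t\ge-b\text{ for all }t\in J\cap(v_0,T]\},\qquad p(T)=\mathbb P(x\in E_T).$$
We require $p(T)>0$ for all $T$. We also write $E_T$ for the event $\{x\in E_T\}$. The model is *Brownian* if its increments after $v_0$ are Brownian.

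After scaling, the probabilities in Theorem 1 come from models. Indeed, optional stopping shows that $\mathbb P(\inf_{[0,T]}X\ge-\eta)>0$ for every $\eta>0$, and for walks also for $\eta=0$.

Since $t\mapsto A_t$ is continuous, $E_T$ and $\{m_{v,T}\ge0\}$ are countable intersections of the same type as $B$. Any two such events are positively correlated for a process with independent increments. To see this, approximate the integrals by increasing functions of finitely many increments and apply Harris's inequality; association is preserved under limits.

**Lemma 5.** There are $c,C>0$, depending only on $K$, such that every model satisfies the following for all $v$ above a model-dependent threshold.

(i) $p(T)\ge c(v/T)^{2/3}p(v)$ for $T\ge v$.

(ii) $\mathbb E[\|x\|_v^2;E_v]\le Cvp(v)$.

(iii) For $y=x\oplus_v\sigma W$ and $T\ge v$,
$$cp(v)G_T(\sqrt v)\le\mathbb P(E_v,\ m_{v,T}(y)\ge0)\le\mathbb P(E_v,\ m_{v,T}(y)\ge-\sqrt v)\le Cp(v)G_T(\sqrt v).$$
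In particular, $\mathbb P(y\in E_T)\asymp p(v)G_T(\sqrt v)$.

*Proof.* By Donsker's theorem, $\mathbb P(x\in\Gamma_v)\ge c$ for large $v$.

For $L\ge2$, the process $1+\sigma W$ stays positive for time $L-1$ and ends above $\sqrt L$ with probability at least $cL^{-1/2}$. Fix an absolute constant $L$ for which this exceeds $L^{-2/3}$. By Donsker's theorem, for large $v$ the following holds: on $\{x_v\ge\sqrt v\}$, the conditional probability that $x\ge0$ on $[v,Lv]$ and $x_{Lv}\ge\sqrt{Lv}$ is at least $L^{-2/3}$. Iterating and using (C1) and (C2), we get
$$\mathbb P(m_{v,T}(x)\ge0)\ge\mathbb P(x\in\Gamma_v,\ x\ge0\text{ on }[v,T])\ge c(v/T)^{2/3}.$$
Positive correlation gives (i).

For (ii), fix an integer $n_1$ from which (i) holds, and consider the martingale
$$N_t=\sum_{n\ge n_1}1_{E_n}(x_{t\wedge(n+1)}-x_{t\wedge n}).$$
On $E_v$ we have $x_t=x_{n_1}+N_t$ for $n_1\le t\le v$. By Doob's inequality and (i),
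$$\mathbb E\|N\|_v^2\le4\sum_{n_1\le n\le v}p(n)\le Cvp(v).$$
Also $\mathbb E\|x\|_{n_1}^2=o(vp(v))$, by (i). This proves (ii).

The lower bound in (iii) follows from positive correlation and Lemma 4(c). The upper bound follows from Lemma 4(b), (ii) and Cauchy–Schwarz. ∎

### 2.3 Small margins are unlikely

A *continuation at scale $u$* of a model $x$ is a process $y$ such that:

- $y=x$ on $[0,u]$;
- its later increments are independent of $x|_{[0,u]}$, and $\mathbb E\sup_{u\le t\le4u}|y_t-y_u|^2\le12u$;
- $y=y\oplus_{4u}\sigma W$.

**Lemma 6.** For every model there is $C$ such that the following hold for all large dyadic $u$, all $T\ge u$, all continuations $y$ at scale $u$ and all $\varepsilon\in[u^{-1/2},1]$.

(a) $\mathbb P\big(E_u,\ |m_{u,T}(y)|\le\varepsilon(\sqrt u+\|y\|_{4u})\big)\le C\varepsilon p(u)G_T(\sqrt u)$.

(b) Let $\Omega_0$ be an event such that $(1_{\Omega_0},y|_{[0,4u]})$ is independent of $W^{4u}$ and $\mathbb P(E_u\cap\Omega_0)\le\varepsilon^2p(u)$. Then
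$$\mathbb P\big(E_u\cap\Omega_0,\ m_{4u,T}(y)\ge-\sqrt u\big)\le C\varepsilon p(u)G_T(\sqrt u).$$

*Proof.* Part (b) follows from Lemma 4(a),(b), Lemma 5(ii) and Cauchy–Schwarz.

For (a), we may assume $J\cap(u,T]\ne\emptyset$. Let $I_1=(u/16,u/8]$ and $I_2=(u/8,u/4]$. Let $y^i$ be $y$ with its increments in $I_i$ set to zero. We first show that
$$\mathbb P\big(|m_{u,T}(y)|\le\ell\mid y^i\big)\le C(1+\ell)/\sqrt u\qquad(\ell\ge0).\tag{3}$$

The law of the increment path over a unit interval can be written as $q\mu_++q\mu_-+(1-2q)\mu_0$ with $q>0$. Here $\mu_\pm$ are supported on paths bounded by a constant $D$, and every endpoint under $\mu_+$ exceeds every endpoint under $\mu_-$ by at least some $d>0$.

Condition on $y^i$, on which unit intervals of $I_i$ use $\mu_\pm$, and on independent samples from all three laws for each unit interval. What remains random is a binomial number $n$ of independent fair signs.

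Flipping one sign from $-$ to $+$ lowers the path by at most $2D$ on one unit interval and raises it by at least $d$ afterwards. By (1), for large $u$ and $t\ge u$, this raises $A_t$ by at least
$$\Big(d-\frac{8\kappa D}u\Big)\int_{u/4}^tK(t-s)\,ds\ge d'\bar K(t),\qquad d'=\frac d{2(1+\kappa)}.$$
So the sign vectors for which the margin lies in a given half-open interval of length $d'$ form an antichain. By Sperner's theorem, their probability is at most $2^{-n}\binom n{\lfloor n/2\rfloor}\le(n+1)^{-1/2}$. Averaging over $n$ proves (3).

Put $H_i=\sqrt u+\|y^i\|_{4u}$. For the index $i$ that minimises $\|y-y^i\|_\infty$ we have $\|y-y^i\|_\infty\le2H_i$, because $y^i$ retains the increments on the other interval. For this index, the event in (a) implies
$$y^i\in E_{u/16},\qquad |m_{u,T}(y)|\le3\varepsilon H_i,\qquad m_{4u,T}(y^i)\ge-5H_i.$$
For each fixed $i$, apply (3), noting that $\varepsilon H_i\ge1$, and then Lemma 4(a),(b). The probability of these three conditions is at most
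$$C\varepsilon G_T(\sqrt u)\,\mathbb E[H_i^2/u;\,E_{u/16}].$$
By Lemma 5(i),(ii), the last expectation is at most $Cp(u)$. ∎

**Remark 7.** The displayed inequalities in Lemma 5(iii), and Lemma 6, use the events $E_v$ only through positive correlation and Lemma 5(i),(ii). They therefore remain true if $m$ and $G$ are formed with a different kernel and time set.

## 3. A ratio limit for Brownian models

Let $w(T)=P_{W,K,J,1}(T)$.

**Proposition 8.** For every Brownian model, $p(T)/w(T)$ converges to a limit in $(0,\infty)$.

*Proof.* By scaling, assume that the variance is one. By Lemma 5(iii), $p/w$ is bounded above and away from zero.

Put $u_k=2^k$ and $I_k=[\sqrt{u_k},2\sqrt{u_k}]$, and let $\rho_k$ be the uniform law on $I_k$. Define *model $k$* as follows. The path is zero before $v_0=u_k$, and from then on it is a Brownian motion with initial law $\rho_k$. We take $b=0$ and impose no constraint $B$. Let $Z_k(T)$ be its survival probability.

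For $u_k\ge2t_0$ we have $Z_k(T)\asymp G_T(\sqrt{u_k})$. The upper bound is Lemma 4(b). For the lower bound, with a fixed positive probability the path is nonnegative up to $8u_k$ and lies in $\Gamma_{8u_k}$; now use Lemma 4(c). So for every Brownian model and all large $k$,
$$p(T)\asymp p(u_k)Z_k(T)\qquad(T\ge u_k),\tag{4}$$
with constants depending only on $K$.

**Step 1: regeneration.** Let $q_k$ be the transition density, over time $u_{k-1}$, of Brownian motion killed at zero. By scaling, there is $\gamma>0$ with $q_k\ge\gamma/\sqrt{u_k}$ on $I_{k-1}\times I_k$ for all $k$. Take independent uniform variables $V_k$ on $[0,1]$. Let $\mathcal F_t$ be generated by $x|_{[0,t]}$ and the $V_k$ with $u_k\le t$.

For $u_{k-1}\ge v_0$, let $D_k$ be the event that
$$x_{u_{k-1}}\in I_{k-1},\quad x>0\text{ on }[u_{k-1},u_k],\quad x_{u_k}\in I_k,\quad V_k\le\frac{\gamma}{\sqrt{u_k}\,q_k(x_{u_{k-1}},x_{u_k})}.$$
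Then
$$\mathbb P(D_k,\ x_{u_k}\in\cdot\mid\mathcal F_{u_{k-1}})=\gamma\,1\{x_{u_{k-1}}\in I_{k-1}\}\,\rho_k(\cdot).\tag{5}$$

Call $k$ a *candidate* if $u_{k-1}$ is clean and $D_k$ occurs. Then $u_k$ is clean too, by (C2). A candidate $k$ is *alive at* $T\ge u_k$ if $A_t(x1_{[u_k,\infty)})\ge0$ for all $t\in J\cap[0,T]$.

Let $R_k$ be the event that $E_{u_k}$ holds, $k$ is a candidate, and no smaller candidate is alive at $u_k$. Put $a_k=\mathbb P(R_k)$.

If $k$ is a candidate, neither the path nor a smaller candidate can die during $(u_{k-1},u_k]$. Hence $R_k$ is the intersection of $D_k$ with an event in $\mathcal F_{u_{k-1}}$. By (5), given $R_k$, the process $x1_{[u_k,\infty)}$ is a copy of model $k$.

Since $u_k$ is clean, neither the path nor a smaller candidate can die after $u_k$ while $k$ is alive. Therefore
$$\mathbb P(E_T,\ k\text{ is the least candidate alive at }T)=a_kZ_k(T)\qquad(u_k\le T).\tag{6}$$
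Summing over $k$ and using (4), we obtain
$$\sum_ka_k/p(u_k)<\infty.\tag{7}$$

**Step 2: creating a candidate.** For every $\varepsilon>0$ there is $c_\varepsilon>0$, depending only on $\varepsilon$ and $K$, with the following property. If $v$ is large and dyadic, and $N\in\mathcal F_v$ satisfies $\mathbb P(N\cap E_{8v})\ge\varepsilon p(v)$, then
$$\mathbb P\big(N\cap E_{32v},\ \log_2(32v)\text{ is a candidate}\big)\ge c_\varepsilon p(v).\tag{8}$$

By Lemma 5(ii), there is $L=L(\varepsilon,K)\ge1$ such that $N\cap E_{8v}\cap\{\|x\|_{8v}\le L\sqrt v\}$ has probability at least $\varepsilon p(v)/2$. Shift this event by the function that is zero on $[0,v]$, linear on $[v,2v]$, and equal to $(\kappa+1)L\sqrt v$ afterwards.

The Cameron–Martin density depends only on $(x_{2v}-x_v)/\sqrt v$, so it is bounded below on the event. The shift preserves $N$ and $E_{8v}$. By (C1), the time $8v$ is clean for the shifted paths. They also satisfy $x_{8v}/\sqrt v\in[\kappa L,(\kappa+2)L]$.

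With conditional probability bounded below, the path then stays positive on $[8v,16v]$ and $D_{\log_2(32v)}$ occurs. By (C2), this proves (8).

**Step 3: regeneration occurs early.** We claim that
$$\lim_{n\to\infty}\limsup_{T\to\infty}\Big(1-\frac1{p(T)}\sum_{k\le n}a_kZ_k(T)\Big)=0.\tag{9}$$
Fix a large $n$, and choose $v$ dyadic with $T/16<v\le T/8$. Then $p(v)\le Cp(T)$. We split $E_T$ into four cases.

1. *The least candidate alive at $v$ is some $k\le n$, and it is alive at $T$.* By (6), this has probability at most $\sum_{k\le n}a_kZ_k(T)$.

2. *It is some $k\le n$, and it dies in $(v,T]$.* Then $A_t(x)\le\int_0^{u_k}K(t-s)x_s\,ds$ for some $t\in J\cap(v,T]$. By (1),
$$-b/\bar K(v)\le m_{v,T}(x)\le4\kappa u_n\|x\|_v/v.$$
By Lemma 6(a), this case has probability $o(p(v))$.

3. *It is some $k>n$.* By (4) and (6), this has probability at most $Cp(v)\sum_{k>n}a_k/p(u_k)$.

4. *No candidate is alive at $v$.* Call this event $N_v$. Suppose that $\mathbb P(N_v\cap E_{8v})\ge\varepsilon p(v)$ for infinitely many $v$. On the event in (8) with $N=N_v$, some $R_k$ with $u_k>v$ occurs. Hence $c_\varepsilon\le\sum_{u_k>v}a_k/p(u_k)$ for infinitely many $v$, contradicting (7). So this case has probability $o(p(v))$.

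Together with (7), these bounds prove (9).

**Step 4: uniqueness of the limit.** Every sequence tending to infinity has a subsequence $(T_i)$ along which
$$h(j)=\lim_iZ_j(T_i)/w(T_i)\in(0,\infty)$$
exists for all $j\ge0$. By (9), every Brownian model satisfies
$$\lim_ip(T_i)/w(T_i)=\sum_ka_kh(k).\tag{10}$$
It remains to show that $h$ does not depend on the sequence.

Write $a_{jk}$ for the coefficients of model $j$. Then (10) gives
$$h(j)=\sum_{k>j}a_{jk}h(k).\tag{11}$$
Put $U_{jj}=1$. For $k>j$, let $U_{jk}$ be the probability that model $j$ survives to $u_k$ and $k$ is a candidate. If $u_l$ is clean, a later time is clean for $x$ exactly when it is clean for $x1_{[u_l,\infty)}$. Decomposing by the least candidate alive at $u_k$ therefore gives
$$U_{jk}=\sum_{j<l\le k}a_{jl}U_{lk}\qquad(k>j).\tag{12}$$
By downward induction on $j$, every nonnegative solution $g$ of (11) satisfies $g(j)\ge U_{jk}g(k)$.

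Apply (8) with $N$ the whole space, using Lemma 5(i). This gives $U_{jk}\ge cZ_j(u_k)$ for large $k$. By (4), $h(j)\asymp Z_j(u_k)h(k)$ for large $k$. Thus
$$U_{jk}h(k)\ge c\,h(j)\qquad\text{for }k\ge k_1(j),\tag{13}$$
with $c>0$ independent of $j$.

Let $h'$ be another subsequential limit. Put $\lambda=\inf_jh'(j)/h(j)$ and $f=h'/h-\lambda\ge0$. Then $g=fh$ solves (11), so (13) gives $f(j)\ge c\limsup_kf(k)$ for every $j$. Since $\inf f=0$, it follows that $f(k)\to0$.

By (11), $f(j)$ is an average of the values $f(k)$ with $k>j$. If $f\not\equiv0$, this fails at the last index where $f$ attains its maximum. Hence $h'=\lambda h$. Applying (10) to $p=w$ gives $\lambda=1$. ∎

**Proposition 9.** If $K(s)=cs^{\alpha-1}$ and $J=\mathbb R_+$, then $w(T)\sim CT^{-\theta(\alpha)}$ with $C\in(0,\infty)$.

*Proof.* By self-similarity, $w(\lambda T)$ is the survival probability up to $T$ with $b=\lambda^{-\alpha-1/2}$. By Proposition 8, $w(\lambda T)/w(T)$ has a positive limit for every $\lambda>0$. So $w$ is regularly varying, and its index is $-\theta$ with $\theta=\theta(\alpha)$, by the definition of $\theta(\alpha)$.

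Scaling also gives
$$Z_j(T)=Z_0(2^{-j}T),\qquad a_{jk}=a_{0,k-j},\qquad U_{jk}=U_{0,k-j}.$$
In particular, $h(j)=2^{j\theta}h(0)$. Put
$$\hat a_n=2^{n\theta}a_{0n},\qquad\hat U_n=2^{n\theta}U_{0n},\qquad z_n=2^{n\theta}Z_0(2^n).$$
By (11), $\hat a$ is a probability distribution, and $\hat a_1=2^\theta\gamma>0$. By (12), $\hat U$ is its renewal sequence. The Erdős–Feller–Pollard theorem says that an aperiodic renewal sequence converges. By (13) and $\hat a_1>0$, we also have $\inf_n\hat U_n>0$.

By (6), $r_n=z_n-\sum_{k=1}^n\hat a_kz_{n-k}$ is nonnegative, and $r_0=1$. Solving the renewal equation gives $z=\hat U*r$. By (4), $z$ is bounded, so $\sum r_n<\infty$. By dominated convergence, $z_n$ has a positive finite limit. The uniform convergence theorem for regularly varying functions extends this from $T=2^n$ to all $T$. ∎

## 4. Two replacement lemmas

The first lemma has an error that is linear in the Lévy measure. This linearity is what makes finite variance sufficient. In this lemma, $\|\cdot\|=\|\cdot\|_3$.

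**Lemma 10.** Let $F$ be a measurable functional of càdlàg paths on $[0,3]$, increasing for the pointwise order, with $0\le F(f)\le1+\|f\|$. Let $Y$ be a centered Lévy process with $\mathbb EY_1^2\le1$, Gaussian variance $\tau^2\ge1/4$ and finite Lévy measure $\mu$. Let $Y'$ equal $Y$ on $[0,1]$ and then continue as a Brownian motion with variance $\tau^2+\int_{|z|\le1}z^2\mu(dz)$. Then, with an absolute constant $C$,
$$|\mathbb EF(Y)-\mathbb EF(Y')|\le C\int\min(|z|^{5/2},|z|)\,\mu(dz).$$

*Proof.* For a deterministic path $f$, put $\Phi(f)=\mathbb EF(\tau W+f)$ and $H=1+\|f\|$.

Let $r$ be a Cameron–Martin function and $\zeta=z\|r'\|_{L^2}/\tau$. Then
$$\Phi(f+zr)=\mathbb E\big[F(\tau W+f)e^{\zeta N-\zeta^2/2}\big]$$
for a standard normal variable $N$. Expanding in Hermite polynomials and using Cauchy–Schwarz gives
$$\Phi(f+zr)=\sum_{j\ge0}c_j\zeta^j,\qquad|c_j|\le CH/\sqrt{j!}.\tag{14}$$

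It follows that
$$|\Phi(\tilde f)-\Phi(f)|\le CH\|\tilde f-f\|\qquad\text{if }\tilde f=f\text{ on }[0,1/2].\tag{15}$$
Indeed, if $\eta=\|\tilde f-f\|\le1$, sandwich $\tilde f$ between $f\pm\eta r$ with $r(t)=\min(1,2t)$, and use (14). If $\eta>1$, use the growth bound on $F$.

**Expansion in the jump size.** Put
$$\varphi_f(z)=\int_1^3\big[\Phi(f+z1_{[s,3]})-\Phi(f)\big]\,ds.$$
We claim that there are numbers $\beta_1,\beta_2$, depending on $f$, such that
$$|\varphi_f(z)-\beta_1z-\beta_2z^2|\le CH|z|^{5/2}\qquad(|z|\le1).\tag{16}$$

Let $|z|\le\rho\le1$ and $\delta=\rho^{3/2}/2$, and define the ramp $r_s(t)=\min(1,(t-s)_+/\delta)$. Then $r_s\le1_{[s,3]}\le r_{s-\delta}$. Put $\Delta_s(z)=\Phi(f+zr_s)-\Phi(f)$. By monotonicity, $\varphi_f(z)$ lies between
$$\int_1^3\Delta_s(z)\,ds\qquad\text{and}\qquad\int_{1-\delta}^{3-\delta}\Delta_s(z)\,ds.$$
By (15), these two integrals differ by at most $CH\delta\rho\le CH\rho^{5/2}$.

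For $r=r_s$ we have $|\zeta|\le3\rho^{1/4}$. Truncating (14) after degree 9 therefore also costs at most $CH\rho^{5/2}$. Taking $\rho=2^{-n}$, we obtain polynomials $P_n$ of degree at most 9, with $P_n(0)=0$, such that
$$|\varphi_f-P_n|\le CH2^{-5n/2}\quad\text{on }[-2^{-n},2^{-n}].$$

By equivalence of norms on polynomials of degree at most 9, the coefficients of $P_0$ are $O(H)$, and the $j$-th coefficient of $P_{n+1}-P_n$ is $O(H2^{n(j-5/2)})$. For $j=1,2$, the $j$-th coefficient of $P_n$ thus converges at this rate to some $\beta_j$. For $j\ge3$, it is $O(H2^{n(j-5/2)})$. Choosing $n$ with $2^{-n-1}<|z|\le2^{-n}$ proves (16).

**Large jumps.** Remove from $Y$ the compensated jumps of size $|z|>1$ on $[1,3]$. By (15) and independence, this changes $\mathbb EF$ by at most $C\int_{|z|>1}|z|\,\mu(dz)$.

**The remaining jumps.** Let $\mu_0=\mu|_{[-1,1]}$, which we may assume is nonzero. For large $n$ there is a positive measure $\mu_n$ on $\{\pm1/n\}$ with the same integrals of $z$ and $z^2$ as $\mu_0$.

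For $\lambda\in[0,1]$, let $f_\lambda$ be the compensated Poisson path with jump measure $\mu$ on $[0,1]$ and $(1-\lambda)\mu_0+\lambda\mu_n$ on $[1,3]$. Its compensator does not depend on $\lambda$, and $\mathbb E\|f_\lambda\|^2\le12$. Differentiating the Poisson series term by term gives
$$\frac d{d\lambda}\mathbb E\Phi(f_\lambda)=\mathbb E\int\varphi_{f_\lambda}(z)\,(\mu_n-\mu_0)(dz).$$
The linear and quadratic terms in (16) cancel. Hence
$$|\mathbb E\Phi(f_1)-\mathbb E\Phi(f_0)|\le C\int|z|^{5/2}\mu_0(dz)+Cn^{-1/2}.$$
As $n\to\infty$, the part of $f_1$ on $[1,3]$ converges in law to a Brownian motion with variance $\int z^2\mu_0(dz)$. By Skorokhod's representation, (15) and uniform integrability, $\mathbb E\Phi(f_1)\to\mathbb EF(Y')$. ∎

Now let $X\in\mathcal X_2$ have variance one. If $X$ is a Lévy process, let $\nu$ be its Lévy measure and $\pi(t)=t$. If $X$ is a random walk, let $\nu$ be its step law and $\pi(t)=\lfloor t\rfloor$.

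For large $u$, put $r=u^{1/3}$. Let $Y^{(u)}$ be the centered Lévy process with Lévy measure $\nu|_{\{|z|>r\}}$ and Gaussian variance $\tau^2=1-\int_{|z|>r}z^2\nu(dz)$.

**Lemma 11.** There is a coupling such that
$$\mathbb P\big(\|X-Y^{(u)}\circ\pi\|_{3u}>3u^{23/48}\big)\le Cu^{-1/6}.$$

*Proof.* In the Lévy case, $X$ is the sum of its compensated jumps of size $|z|>r$ and an independent centered Lévy process $X'$. The latter has variance $\tau^2$ and satisfies $\mathbb E(X'_1)^4\le3+r^2$. By Doob's inequality and a union bound,
$$\mathbb P\Big(\sup_{t\le3u}|X'_t-X'_{\lfloor t\rfloor}|>u^{23/48}\Big)\le Cur^2u^{-23/12}=Cu^{-1/4}.$$

In the random walk case, let $q=\nu(|z|>r)\le r^{-2}$. Write a step as $\xi'+\beta\xi''-\beta\xi'$ with three independent variables. Here $\beta$ is Bernoulli$(q)$, and $\xi'$ and $\xi''$ have law $\nu$ conditioned on $|z|\le r$ and on $|z|>r$ respectively (take $\xi''=0$ if $q=0$). Center the three corresponding walks.

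- The third walk has variance $O(uq)$ at time $3u$. It stays within $u^{23/48}$ of zero outside probability $O(u^{-1/6})$.
- The second walk can be coupled to equal the compensated jump part of $Y^{(u)}$ at all integer times up to $3u$, outside probability $3uq^2=O(u^{-1/3})$.
- The first walk, which we call $X'$, is independent of the second. Its steps have variance $\tau^2+O(r^{-2})$ and fourth moment $O(r^2)$.

In both cases, use the Skorokhod embedding $X'_k=W_{T_k}$, independently of the large jumps. The increments of $(T_k)$ are i.i.d., with mean $\mathbb E(X_1')^2$ and second moment at most $C\mathbb E(X_1')^4$. By Kolmogorov's inequality,
$$\mathbb P\Big(\max_{k\le3u}|T_k-k\tau^2|>u^{11/12}\Big)\le Cur^2u^{-11/6}=Cu^{-1/6}.$$
Outside an event of superpolynomially small probability, $W$ oscillates by at most $u^{23/48}$ on every subinterval of $[0,4u]$ of length $2u^{11/12}$. Take $W_{\tau^2t}$ as the Gaussian part of $Y^{(u)}$. ∎

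## 5. Proofs of the main results

### 5.1 Theorem 1: changing the process

Scale $X$ to have variance one, and let $E_T$ and $p(T)$ belong to the model of $X$. We show that $p(T)/w(T)$ has a limit in $(0,\infty)$.

For large dyadic $v$ define
$$\sigma(v)^2=1-\int_{z^2>v/2}z^2\nu(dz),\qquad Q_T(v)=\mathbb P\big(X\oplus_v\sigma(v)W\in E_T\big).$$
Note that $Q_T(v)=p(T)$ when $v\ge T$. Put
$$e(u)=u^{-1/48}+\big(\sigma(4u)-\sigma(2u)\big)+\int\min\big(|z|^{5/2}u^{-1/4},|z|u^{1/2}\big)\,\nu(dz).$$
Then $\sum_{u\text{ dyadic}}e(u)<\infty$. Indeed, the middle term telescopes, and the dyadic sum of the integrands is at most $Cz^2$.

We claim that, for large dyadic $u$ and all $T\ge2u$,
$$|Q_T(4u)-Q_T(2u)|\le Ce(u)\,p(u)G_T(\sqrt u).\tag{17}$$

**A comparison principle.** Let $y,y'$ be continuations at scale $u$ driven by the same $W^{4u}$. Let $\lambda\in[1,2]$, and let $\varepsilon\ge u^{-1/2}$ be small. Suppose that, outside an event $\Omega_0$ as in Lemma 6(b),
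$$\|y-\lambda y'\|_\infty\le\varepsilon(\sqrt u+\|y\|_{4u}).$$
If $\Omega_0$ fails and exactly one of $y,y'$ lies in $E_T$, then $E_u$ holds and
$$|m_{u,T}(y)|\le\|y-\lambda y'\|_\infty+2b/\bar K(u).$$
Use Lemma 6(a) off $\Omega_0$, and Lemma 6(b) for both processes on $\Omega_0$. This gives
$$|\mathbb P(y\in E_T)-\mathbb P(y'\in E_T)|\le C\varepsilon p(u)G_T(\sqrt u).\tag{18}$$

**Proof of (17).** Put $\sigma=\sigma(2u)$. We pass from $X\oplus_{4u}\sigma(4u)W$ to $X\oplus_{2u}\sigma W$ in four steps.

1. Replace $\sigma(4u)$ by $\sigma$ after time $4u$. With $\lambda=\sigma(4u)/\sigma$ we have $y-\lambda y'=(1-\lambda)X_{\cdot\wedge4u}$. So (18) applies with $\varepsilon=Ce(u)$.

2. Replace the increments of $X$ on $[u,4u]$ by those of $Y^{(u)}\circ\pi$, using Lemma 11. The exceptional event is independent of $E_u$. So (18) applies with $\varepsilon=Cu^{-1/48}$.

3. Replace the increments of $Y^{(u)}\circ\pi$ on $[2u,4u]$ by those of $\sigma W\circ\pi$. To estimate the change, condition on $X|_{[0,u]}$. For a path $f$ on $[0,3]$, let $F(f)$ be the probability of $E_T$ when the process equals $X_u+\sqrt u\,f(\pi(t-u)/u)$ for $t\in[u,4u]$ and then continues by $\sigma W$. This functional is increasing. By Lemma 4,
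$$0\le F(f)\le C1_{E_u}G_T(\sqrt u)\big(1+\|X\|_u/\sqrt u\big)(1+\|f\|_3).$$
Apply Lemma 10 to $Y_t=Y^{(u)}_{ut}/\sqrt u$. The variance in that lemma is $1-\int_{|z|>\sqrt u}z^2\nu(dz)=\sigma^2$, and its error integral is at most $e(u)$. Average over $X|_{[0,u]}$ using Lemma 5(ii). The change is at most $Ce(u)p(u)G_T(\sqrt u)$.

4. Replace $Y^{(u)}\circ\pi$ by $X$ on $[u,2u]$, and $\sigma W\circ\pi$ by $\sigma W$ on $[2u,4u]$. By Lemma 11 and the Brownian modulus of continuity, (18) applies with $\varepsilon=Cu^{-1/48}$.

This proves (17).

**Conclusion.** By Lemma 5(i),(iii), $Q_T(2u)\ge cp(u)G_T(\sqrt u)$ for $T\ge2u$. Hence
$$|Q_T(4u)/Q_T(2u)-1|\le Ce(u).$$
This is trivially true for $T<2u$ as well. So $\log Q_T(v)\to\log p(T)$ as $v\to\infty$, uniformly in $T$.

For each fixed large $v$, $Q_T(v)$ is the survival probability of a Brownian model with $v_0=v$ and $B=E_v$. By Proposition 8, $\log(Q_T(v)/w(T))$ has a finite limit as $T\to\infty$. By uniform convergence, so does $\log(p(T)/w(T))$.

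### 5.2 Theorem 1: changing the kernel and the time set

Section 5.1 applies to every kernel and time set. It remains to compare $P_{W,\tilde K,J,1}$ with $P_{W,K,\mathbb R_+,1}$, where $\tilde K=K$ is allowed. We may assume $\delta\le1/2$.

Let $\tilde A,\tilde E_T,\tilde p$ refer to the model $(W,\tilde K,J,1)$. Let $A,m,G$ refer to $(K,\mathbb R_+)$, and recall Remark 7. For large dyadic $u$ put
$$\tilde Q_T(u)=\mathbb P\big(\tilde E_{u\wedge T},\ A_t(W)\ge-1\text{ for all }t\in(u,T]\big).$$
For $T\le u$ this equals $\tilde p(T)$. For $T\ge u$ it is at least $c\tilde p(u)G_T(\sqrt u)$, by Lemma 5(iii).

Let $\Omega_0$ be the event that $\|W\|_{2u}>u^{(1+\delta)/2}$, or that $W$ oscillates by more than $u^{1/4}$ on some unit subinterval of $[0,2u]$. Its probability decays faster than any power of $u$, whereas $\tilde p(u)\ge cu^{-2/3}$. Off $\Omega_0$, for $t\in[u,2u]$,
$$|A_t-\tilde A_t|+|A_t-\tilde A_{\lfloor t\rfloor}|\le Cu^{(1-\delta)/2}\bar K(t).$$

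Suppose that $\Omega_0$ fails and exactly one of the events defining $\tilde Q_T(u)$ and $\tilde Q_T(2u)$ occurs. Then $\tilde E_u$ holds, and the last display gives $|m_{u,T}(W)|\le Cu^{(1-\delta)/2}$. By both parts of Lemma 6,
$$|\tilde Q_T(2u)/\tilde Q_T(u)-1|\le Cu^{-\delta/2},$$
uniformly in $T$.

For fixed $u$, $\tilde Q_T(u)$ comes from a Brownian model for $(K,\mathbb R_+)$. Proposition 8 and uniform convergence finish the proof as in Section 5.1. ∎

### 5.3 Theorem 2

Apply Theorem 1 with the reference kernel $cs^{\alpha-1}$, and then Proposition 9. ∎

### 5.4 Corollary 3

Take $X=S^{(1)}$, $J=\mathbb N_0$ and $K(s)=\binom{\lfloor s\rfloor+r-1}{r-1}$. Then $A_{n+1}(X)=S_n^{(r+1)}$, and Theorem 2 applies with $\alpha=r$. This proves the first assertion.

For the second, change signs as before and take $b=0$. Let
$$E_T^\circ=\{A_t>0\text{ for all integers }2\le t\le T\}\subset E_T,$$
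and define $p^\circ$ and $Q_T^\circ$ using this set.

The set $E_T^\circ$ is increasing. If two paths agree on $[0,u]$ and only the first lies in $E_T^\circ$, their margins are $\ge0$ and $\le0$ respectively. The proof of (17) uses only these properties and the inclusion in $E_T$. So for $T\ge2u$,
$$|Q_T^\circ(4u)-Q_T^\circ(2u)|\le Ce(u)p(u)G_T(\sqrt u)\le Ce(u)w(T).$$
The last inequality uses $p\asymp w$ and Lemma 5(iii).

For fixed $v$ and integer $t>v$, the variable $A_t(X\oplus_v\sigma(v)W)$ has no atoms. Hence $Q_T^\circ(v)$ comes from a Brownian model with $B=E_v^\circ$. By Proposition 8 and uniform convergence, $p^\circ(T)/w(T)$ has a finite limit. The limit is positive, because conditioning on the first step gives $p^\circ(T+1)\ge\mathbb P(X_1>0)\,p(T)$. Finally, $w(T)\sim CT^{-\theta(r)}$ by Theorem 2. ∎

## References

[AD] F. Aurzada and S. Dereich, Universality of the asymptotics of the one-sided exit problem for integrated processes, *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013), 236–251. arXiv:1008.0485.

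[AGKW] M. Aizenman, F. Germinet, A. Klein and S. Warzel, On Bernoulli decompositions for random variables, concentration bounds, and spectral localization, *Probab. Theory Related Fields* 143 (2009), 219–238.

[AK] F. Aurzada and M. Kilian, Asymptotics of the persistence exponent of integrated fractional Brownian motion and fractionally integrated Brownian motion. arXiv:2007.01254.

[AS] F. Aurzada and T. Simon, Persistence probabilities and exponents, in *Lévy Matters V*, Lecture Notes in Math. 2149, Springer, 2015, 183–224.

[BBT] Q. Berger, L. Béthencourt and C. Tardif, Persistence problems for additive functionals of one-dimensional Markov processes. arXiv:2304.09034.

[DDG] A. Dembo, J. Ding and F. Gao, Persistence of iterated partial sums, *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013), 873–884. arXiv:1205.5596.

[DW] D. Denisov and V. Wachtel, Exit times for integrated random walks, *Ann. Inst. H. Poincaré Probab. Statist.* 51 (2015), 167–193. arXiv:1207.2270.

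[M] C. Mönch, Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion. arXiv:2607.21374.

[S] Ya. G. Sinai, Distribution of some functionals of the integral of a random walk, *Theoret. Math. Phys.* 90 (1992), 219–241.

[V] V. Vysotsky, Positivity of integrated random walks, *Ann. Inst. H. Poincaré Probab. Statist.* 50 (2014), 195–213.
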